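\documentclass{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\Nor}{\mathcal{N}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\epsilon}
\newcommand{\fmin}{f_{\min}}
\newcommand{\fmax}{f_{\max}}
\newcommand{\favg}{f_{\rm avg}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Id}{\mathrm{Id}}
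\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Hardness of bound-constrained polynomial optimization]{Bound-constrained polynomial optimization is hard to approximate within polynomial factors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Polynomial optimization, bound-constrained optimization, hardness of approximation, Gap-ETH}
\subjclass[2020]{90C23, 90C26, 90C60, 68Q17}

\begin{abstract}
We study how well a polynomial $f$ of fixed degree $d$ can be minimized over the hypercube $[0,1]^n$ in polynomial time. The elementary upper bound $f^H_d$ of de Klerk, Lasserre, Laurent and Sun closes at least a fraction $(12n)^{-d}$ of the gap between the average of $f$ and its minimum. We prove that, under the gap exponential time hypothesis (Gap-ETH), there is a constant $c>0$ such that, for every $d\ge4$, no polynomial-time algorithm can always close a fraction $n^{-cd}$. Hence the best possible guarantee is $n^{-\Theta(d)}$. Earlier worst-case hardness factors for fixed degree were smaller than every power of $n$. The same reduction shows that constraint satisfaction problems of arity four are hard to approximate within a fixed power of their size. It encodes $N$ Boolean variables in an orthogonal matrix of order much smaller than $N$, and rests on a rigidity property of Gaussian channels.
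\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a polynomial of degree at most $d$ in $n$ variables, let $\K=[0,1]^n$, and set
\[
\fmin=\min_{\x\in\K}f(\x),\qquad \fmax=\max_{\x\in\K}f(\x),\qquad \favg=\int_\K f(\x)\,d\x .
\]
Integrating $f$ against any probability density on $\K$ gives an upper bound on $\fmin$. Lasserre \cite{Las} used densities that are sums of squares. De Klerk, Lasserre, Laurent and Sun \cite{KLLS} used products of beta densities, which leads to the bounds
\begin{equation}\label{eq:fH}
f^H_k=\min_{(\eta,\beta)\in\N^{2n},\ |\eta+\beta|=k}\ \frac{\int_\K f(\x)\,\x^\eta(\1-\x)^\beta\,d\x}{\int_\K \x^\eta(\1-\x)^\beta\,d\x}.
\end{equation}
These decrease from $f^H_0=\favg$ to $\fmin$, and only elementary calculations are needed to evaluate them. Much is now known about the convergence of such hierarchies when $f$ is fixed and $k$ grows; see \cite{KHL} and the survey \cite{LS}.

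The motivation in \cite{KLLS} also concerns the opposite regime. For fixed $k$, the bound $f^H_k$ takes time polynomial in $n$, whereas grid search takes exponential time. That paper also asks whether the stronger bound $f^{beta}_k$, in which $\eta$ and $\beta$ are nonnegative real vectors, can be approximated in time polynomial in $k$ and $n$. Behind both points lies the question of what can be guaranteed in polynomial time, by any method. We say that a number $\hat f$ is an \emph{upper bound with ratio $\theta$} if
\begin{equation}\label{eq:ratio}
\fmin\le\hat f\le\favg-\theta\,(\favg-\fmin).
\end{equation}
For square-free polynomials, this measures the advantage over a random assignment in the sense of H\aa stad and Venkatesh \cite{HV}.

The known results are easiest to state for square-free forms in the variables $2x_i-1$. For quadratic forms one can achieve a ratio $\Omega(1/\log n)$ \cite{CW}. For cubic forms Khot and Naor \cite{KN} achieve $\Omega(\sqrt{(\log n)/n})$, and for $d$-linear forms He, Li and Zhang \cite{HLZ} achieve $\Omega(n^{1-d/2})$. On the negative side, a ratio $2^{-(\log n)^{1-\eta}}$ is impossible for $d\ge3$ and $\eta>0$, unless NP has quasi-polynomial algorithms \cite{HV}. Thus the algorithms lose a power of $n$, and the hardness factor is smaller than every such power. Polynomial losses are known for particular relaxations (see \cite{Gho} and the references there, for the sphere), and under assumptions on random instances. To our knowledge, hardness within a fixed power of $n$ had not been derived from a standard worst-case hypothesis, for any fixed degree.

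The same gap is well known for constraint satisfaction problems (CSPs) of fixed arity over large alphabets. There a polynomial hardness factor would follow from the sliding scale conjecture of Bellare, Goldwasser, Lund and Russell \cite{BGLR}, and almost polynomial factors are known \cite{DFKRS}. Dinur and Manurangsi \cite{DM} obtain a factor that is polynomial in the number of variables, but not in the size of the alphabet. The result closest to ours is due to Dinur \cite{Din}. She shows that, under the gap exponential time hypothesis (Gap-ETH), label cover instances of size $n$ have no polynomial-time $n^{o(1)}$-approximation. In her reduction the exponent of the hardness factor tends to zero as the exponent of the running time grows. It therefore leaves room for an $n^{\eta}$-approximation in polynomial time for every $\eta>0$.

\subsection*{Contribution}
Our main result, Theorem \ref{th:main}, excludes this possibility for polynomial optimization:
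\begin{center}
{\it Under Gap-ETH there is a constant $c>0$ such that, for every $d\ge4$, no polynomial-time\\ algorithm computes upper bounds with ratio $n^{-cd}$ for all polynomials of degree at most $d$.}
\end{center}
A short argument shows that $f^H_d$ has ratio $(12n)^{-d}$. So the best ratio attainable in polynomial time is $n^{-\Theta(d)}$, and the elementary bounds \eqref{eq:fH} are optimal up to the constant in the exponent. For $d\ge8$ the same holds for the error relative to the range $\fmax-\fmin$. The theorem also answers the question on $f^{beta}_k$ in the negative. Finally, we obtain a fixed polynomial hardness factor for CSPs of arity four (Corollary \ref{cor:csp}).

To prove this we turn a formula with $N$ variables into a quartic polynomial of size $e^{O(m)}$ with a gap $e^{\Omega(m)}$. Here $m$ is of order $N/\kappa$ with $\kappa$ arbitrarily large, and the implied constants must not depend on $\kappa$. It is easy to sample $m$ clauses with $O(m)$ random bits. The difficulty is to ensure that the values reported for different samples come from one assignment, since the usual consistency tests spend about $m\log\kappa$ bits on naming positions.

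We split the assignment into words of constant length and guess the sorted list of these words. What remains unknown is a permutation, which we regard as an orthogonal matrix of order $m$. This matrix is never written down. It is only applied to three Gaussian vectors, and each of them is described by $O(m)$ bits. The main step (Lemma \ref{lem:linear}) shows that a nearly optimal solution must act on these vectors as an orthogonal matrix, even if it is optimal only up to a factor $e^{-\eps m}$.

Some ingredients are borrowed. Guessing a multiset so that a solution becomes a permutation is a device from exact lower bounds for subgraph isomorphism \cite{CFG}. Conditioning on one answer to single out one strategy comes from direct product testing \cite{IKW}. The passage from multilinear forms to entropies is the duality of \cite{CC}. Encoding several matrices in one block matrix is classical in the study of unitary similarity.

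\subsection*{Organization of the paper}
Section \ref{sec:prel} collects the tools, and Section \ref{sec:pos} gives the guarantee for $f^H_d$. In Section \ref{sec:form} we construct the quartic form and bound it from below for satisfiable formulas. In Section \ref{sec:sound} we bound it from above for formulas that are far from satisfiable. The hardness results follow in Section \ref{sec:main}, and Section \ref{sec:concl} lists what remains open.

\section{Notation, definitions and preliminary results}\label{sec:prel}

We write $[n]=\{1,\dots,n\}$, and logarithms are natural. The symbols $\la\cdot,\cdot\ra$ and $\|\cdot\|$ denote the Euclidean inner product and norm for vectors, and the Frobenius ones for matrices. The operator norm is $\|\cdot\|_{\op}$ and the identity matrix is $\Id$. The orthogonal factor in a polar decomposition of a square matrix is called its polar factor. It is a nearest orthogonal matrix in the Frobenius norm. Constants implied by $O(\cdot)$ are absolute unless stated otherwise.

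\subsection{The complexity assumption}
A 3-CNF formula is \emph{$\gamma$-far from satisfiable} if every assignment violates at least a fraction $\gamma$ of its clauses.

\begin{assumption}[Gap-ETH \cite{Din,MR}]\label{ass:gap}
There are $\gamma,\delta>0$ and $\Delta\in\N$ for which no algorithm solves the following problem in time $O(2^{\delta N})$. Given a 3-CNF formula with $N$ variables, each occurring in at least one and at most $\Delta$ clauses, decide whether it is satisfiable or $\gamma$-far from satisfiable.
\end{assumption}

The usual formulation requires only $O(N)$ clauses. The two are equivalent by the linear-size reduction in \cite{PY}.

\subsection{Entropy and Gaussian measures}
We denote Shannon entropy by $H$, differential entropy by $\Ent$ and mutual information by $I$. Let $\nu$ be a probability measure that may depend on a random variable $Z$. Then $\KL(Y|Z\,\|\,\nu)$ is the expected relative entropy, with respect to $\nu$, of the conditional law of $Y$ given $Z$. We use the chain rule, data processing, and the identity
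\begin{equation}\label{eq:addcond}
\KL(Y|Z,Z'\,\|\,\nu)=\KL(Y|Z\,\|\,\nu)+I(Y;Z'|Z).
\end{equation}

Our estimates involve a dimension $m$ and a parameter $\eps\in(0,1)$. For real numbers we write
\[
s\lesssim t\quad\text{if}\quad s\le t+c_1\eps^{c_2}m
\]
for some \emph{absolute} constants $c_1,c_2>0$. We write $s\approx t$ if $s\lesssim t\lesssim s$. For random vectors or matrices, $Y\simeq Y'$ means $\E\|Y-Y'\|^2\approx0$. In that case, by the Cauchy--Schwarz inequality, $\E\la Y,Y''\ra\approx\E\la Y',Y''\ra$ whenever $\E\|Y''\|^2=O(m)$.

A covariance matrix $\Sigma$ is \emph{well conditioned} if it has order $O(m)$ and $\|\Sigma\|_{\op},\|\Sigma^{-1}\|_{\op}=O(1)$. For such a matrix, we say that $Y$ is \emph{nearly $\Nor(0,\Sigma)$ given $Z$} if $\KL(Y|Z\,\|\,\Nor(0,\Sigma))\approx0$. When $\Sigma=\Id$ we say \emph{nearly standard}.

\begin{lemma}\label{lem:gauss}
Let $Y$ be nearly $\Nor(0,\Sigma)$ given $Z$.
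\begin{itemize}
\item[(a)] There is a vector $G\sim\Nor(0,\Sigma)$, generated from $(Y,Z)$ and fresh randomness, which is independent of $Z$ and satisfies $G\simeq Y$.
\item[(b)] If the matrix $S$ is a function of $Z$ and $\|S\|_{\op}=O(1)$, then $\E\la Y,SY\ra\approx\E\la S,\Sigma\ra$.
\item[(c)] $\Ent(Y|Z)\approx\Ent(\Nor(0,\Sigma))$.
\end{itemize}
\end{lemma}

\begin{proof}
Talagrand's inequality \cite{Tal} states that a law with relative entropy $t$ with respect to $\Nor(0,\Sigma)$ can be coupled with $\Nor(0,\Sigma)$ at mean square distance at most $2\|\Sigma\|_{\op}t$. Applying it conditionally on $Z$ gives (a), and (b) follows from (a). For (c), apply (b) to the identity
\[
\KL(Y|Z\,\|\,\Nor(0,\Sigma))=\Ent(\Nor(0,\Sigma))-\Ent(Y|Z)+\tfrac12\big(\E\la Y,\Sigma^{-1}Y\ra-\la\Sigma^{-1},\Sigma\ra\big).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:tensor}
Let $\nu$ be a Gaussian law on $\R^m\times\R^m$ whose covariance has its spectrum in $[s,t]$, where $s>0$. Let $\nu_{1|2}$ and $\nu_{2|1}$ be its conditional laws. If $\KL(Y_1,Y_2\,\|\,\nu)$ is finite, then
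\[
\KL(Y_1,Y_2\,\|\,\nu)\le\frac ts\big(\KL(Y_1|Y_2\,\|\,\nu_{1|2})+\KL(Y_2|Y_1\,\|\,\nu_{2|1})\big).
\]
\end{lemma}

\begin{proof}
Take a linear form in each of the two components, both of variance one under $\nu$. Their difference has variance at least $2s/t$. So all canonical correlations of $\nu$ are at most $\sigma=1-s/t$. Nelson's hypercontractive inequality \cite{Nel} then gives
\[
\int\phi_1(y_1)\phi_2(y_2)\,d\nu\le\|\phi_1\|_{L^{1+\sigma}(\nu_1)}\|\phi_2\|_{L^{1+\sigma}(\nu_2)},
\]
where $\nu_1,\nu_2$ are the marginals. Let $\phi_i^{1+\sigma}$ be the density of $Y_i$ with respect to $\nu_i$. The Gibbs variational inequality yields
\[
\KL(Y_1\|\nu_1)+\KL(Y_2\|\nu_2)\le(1+\sigma)\,\KL(Y_1,Y_2\,\|\,\nu).
\]
Subtract both sides from $2\,\KL(Y_1,Y_2\,\|\,\nu)$ and use the chain rule.
\end{proof}

\subsection{Expanders and permutations}
The first fact is the hitting property of walks on expander graphs; see \cite[Chapter 4]{Vad}.

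\begin{lemma}\label{lem:walk}
On any finite set one can construct in polynomial time a regular multigraph of degree $O(1)$ with the following property. For every $m$ and every subset of density $\theta$, at most a fraction $e^{-\theta m/2}$ of the walks with $m$ steps avoid the subset.
\end{lemma}

\begin{lemma}\label{lem:kassabov}
There is an absolute constant $J\ge5$ such that for every $T\ge2$ there are permutation matrices $E_5,\dots,E_J$ of order $T$ with the following property. For every $p$ and every matrix $M$ of order $pT$ with $\|M\|_{\op}\le1$, some matrix $Q$ of order $p$ satisfies
\[
\|M-Q\otimes\Id_T\|^2=O\Big(p+\sum_{j=5}^J\|M(\Id_p\otimes E_j)-(\Id_p\otimes E_j)M\|^2\Big).
\]
\end{lemma}

\begin{proof}
By Kassabov's theorem \cite{Kas}, the symmetric groups have generating sets of bounded size whose Cayley graphs have a uniform spectral gap. Hence, in any orthogonal representation, the squared distance from a vector to its group average is at most a constant times the sum of its squared displacements under the generators. Apply this to $M$, letting a permutation matrix $E$ act by conjugation with $\Id_p\otimes E$.

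The average of $M$ has the form $Q\otimes(\Id_T-P)+Q'\otimes P$, where $P=\1\1^\top/T$ and $\|Q\|_{\op},\|Q'\|_{\op}\le1$. Its squared distance from $Q\otimes\Id_T$ is $\|Q-Q'\|^2\le4p$.
\end{proof}

\begin{lemma}\label{lem:code}
Let $\kappa,T\in\N$ with $T\ge8\cdot9^\kappa$, and let $L=\kappa T$. One can assign to each $\tau\in\{0,1,*\}^L$ a permutation matrix $\pi(\tau)$ of order $T$ such that $\|\pi(\tau)-\pi(\tau')\|^2\ge T$ for all $\tau\ne\tau'$.
\end{lemma}

\begin{proof}
At most $2^T\lfloor T/2\rfloor!$ permutations agree with a given one in more than $T/2$ places. A greedy choice therefore gives at least $T!/(2^T\lfloor T/2\rfloor!)\ge(T/8)^{T/2}\ge3^L$ permutations, any two of which differ in at least $T/2$ places.
\end{proof}

\section{A guarantee for the bound $f^H_d$}\label{sec:pos}

We begin with the positive side. The exponent below is weaker than the one obtained in \cite{HLZ} by semidefinite programming, but it is achieved by elementary calculations.

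\begin{proposition}\label{prop:pos}
If $f$ has degree at most $d$, then $f^H_d$ is an upper bound with ratio $(12n)^{-d}$.
\end{proposition}

\begin{proof}
Consider the shifted Legendre polynomials $P_j(t)=\sum_{i=0}^j(-1)^{j-i}\binom ji^2t^i(1-t)^{j-i}$ and their products $P_\alpha(\x)=\prod_iP_{\alpha_i}(x_i)$. For $|\alpha|\le d$ we have $|P_\alpha|\le1$ on $\K$ and $\int_\K P_\alpha^2=\prod_i(2\alpha_i+1)^{-1}\ge3^{-d}$. Write $f=\favg+\sum_{0<|\alpha|\le d}c_\alpha P_\alpha$. The sum has at most $(2n)^d$ terms, so $|c_\alpha|\ge(2n)^{-d}(\favg-\fmin)$ for some $\alpha$.

Comparing with $1=\sum_i\binom jit^i(1-t)^{j-i}$ shows that $\sigma=1-\operatorname{sign}(c_\alpha)2^{-d}P_\alpha$ is a nonnegative combination of the terms $\x^\eta(\1-\x)^\beta$ with $\eta+\beta=\alpha$. Multiplying by a power of $x_1+(1-x_1)$ raises their degree to $d$. As $\int_\K\sigma=1$, we get $f^H_d\le\int_\K f\sigma\le\favg-6^{-d}|c_\alpha|$.
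\end{proof}

\section{Constructing a quartic form from a formula}\label{sec:form}

\subsection{Forms on products of balls}
It is convenient to optimize first over a product of Euclidean balls.

\begin{definition}
A \emph{table} is a finite set $\Omega$ together with maps $q_j$ and $\ell_j$ on $\Omega$, for $j\in[4]$. Their values are called questions and labels. The value of the table is
\[
\val(\Omega)=\max\Big\{\sum_{\omega\in\Omega}\prod_{j=1}^4z_j\big(q_j(\omega),\ell_j(\omega)\big)\ :\ \sum_\ell z_j(q,\ell)^2\le1\ \text{ for all }j\text{ and }q\Big\}.
\]
A subset $\Omega'\subseteq\Omega$ is \emph{consistent} if, on $\Omega'$, each $\ell_j$ is a function of $q_j$.
\end{definition}

Choosing the $z_j$ with values in $\{0,1\}$ shows that $\val(\Omega)\ge|\Omega'|$ for every consistent subset $\Omega'$.

\begin{lemma}\label{lem:cube}
From a nonempty table one can compute in polynomial time a positive integer $s$ and a square-free quartic form $F$ in the variables $2x_i-1$, with integer coefficients and $n=O(|\Omega|^3)$ variables, such that
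\[
F_{\rm avg}=0,\qquad F_{\min}=-F_{\max},\qquad \tfrac19\,s^4\,\val(\Omega)\le F_{\max}\le s^4\,\val(\Omega).
\]
\end{lemma}

\begin{proof}
Take a $4$-wise independent family $\chi_1,\dots,\chi_s$ of sign vectors indexed by the labels, with $s=O(|\Omega|^2)$ \cite{ABI}. For a vector $u$ and a uniformly random $k\in[s]$, the number $\la u,\chi_k\ra$ has second moment $\|u\|^2$ and fourth moment at most $3\|u\|^4$. By H\"older's inequality,
\[
\|u\|/\sqrt3\le\frac1s\sum_k|\la u,\chi_k\ra|\le\|u\|.
\]
So the zonotope $\{\sum_k(2x_k-1)\chi_k:\x\in[0,1]^s\}$ lies between the balls of radii $s/\sqrt3$ and $s$ about the origin. Define $F$ by substituting $z_j(q,\cdot)=\sum_k(2x_{j,q,k}-1)\chi_k$. The claims follow because $F$ is linear in each of four disjoint groups of variables $2x_{j,q,k}-1$.
\end{proof}

\begin{lemma}\label{lem:entropy}
For every nonempty table there is a random element $\omega\in\Omega$ with
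\[
\log\val(\Omega)\le H(\omega)-\frac12\sum_{j=1}^4H\big(\ell_j(\omega)\,|\,q_j(\omega)\big).
\]
\end{lemma}

\begin{proof}
Take an optimal solution with $z_j\ge0$, and choose $\omega$ with probability proportional to $\prod_jz_j(q_j(\omega),\ell_j(\omega))$. Then $\log\val(\Omega)=H(\omega)+\frac12\sum_j\E\log z_j(q_j,\ell_j)^2$. Since $\sum_\ell z_j(q,\ell)^2\le1$, Gibbs' inequality gives $\E\log z_j(q_j,\ell_j)^2\le-H(\ell_j|q_j)$.
\end{proof}

\subsection{The table of a formula}\label{sec:table}
Let $\varphi$ be a formula as in Assumption \ref{ass:gap}. Fix a small $\eps>0$ with $1/\eps\in\N$. Fix also an integer $\kappa\ge1$ and an integer $T\ge\max\{8\cdot9^\kappa,1/\eps\}$. We assume throughout that $N$ is large in terms of these constants. With $J$ from Lemma \ref{lem:kassabov}, set
\begin{equation}\label{eq:par}
L=\kappa T,\qquad p=\lceil N/L\rceil,\qquad m=JpT,\qquad R=\eps^{-2}.
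\end{equation}
Then $JN/\kappa\le m\le2JN/\kappa$ and $p\le\eps m$.

After adding dummy variables, split the variables into $p$ groups of size $L$. A partial assignment is then a sequence $\alpha=(\alpha_1,\dots,\alpha_p)$ of elements of $\{0,1,*\}^L$, where $*$ marks an unassigned variable. Let $\Pi(\alpha)$ be the block-diagonal matrix with blocks $\pi(\alpha_1),\dots,\pi(\alpha_p)$. Let $\RR$ be the set of walks with $m$ steps in the graph of Lemma \ref{lem:walk} on the clauses of $\varphi$.

A \emph{list} is a lexicographically sorted sequence of $p$ pairs $(w_s,\tau_s)$, where $w_s\in\{0,1\}^L$ extends $\tau_s\in\{0,1,*\}^L$. There are at most $(p+1)^{6^L}$ lists, which is polynomial in $N$. We define one table for each list $(w,\tau)$.

We need some matrices of order $m$, each consisting of $J\times J$ blocks of order $pT$. Let $D$ be block-diagonal with blocks $\Id,2\,\Id,\dots,J\,\Id$. For matrices $V,V'$ of order $pT$ put
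\[
\mathsf A(V,V')=D+U-U^\top,
\]
where the only nonzero blocks of $U$ are
\[
U_{1j}=\Id\quad(2\le j\le J),\qquad U_{23}=V,\qquad U_{24}=V',\qquad U_{2j}=\Id_p\otimes E_j\quad(5\le j\le J).
\]
Let $[V]=\mathsf A(V,0)-\mathsf A(0,0)$, so that $[V]$ has the blocks $V$ and $-V^\top$ in positions $(2,3)$ and $(3,2)$. Set
\[
A=\mathsf A(\Pi(w),\Pi(\tau)),\qquad B_\alpha=\mathsf A(0,\Pi(\alpha)),\qquad \lambda=\frac1{4J},\qquad C=\lambda A .
\]
Since $\|A\|_{\op}\le2J$, we have $\|C\|_{\op}\le1/2$. Let $\mu$ be the Gaussian law of $(a_0,a_0+g_1,a_0+g_2)\in\R^{3m}$, where $a_0\sim\Nor(0,\Id)$ is independent of
\[
(g_1,g_2)\sim\Nor(0,\Sigma),\qquad \Sigma=\begin{pmatrix}\Id&C^\top\\C&\Id\end{pmatrix}.
\]
The covariance matrix of $\mu$ is well conditioned.

\begin{definition}\label{def:table}
The table $\Omega$ of a list consists of the tuples
\[
\omega=(r,\alpha,a_0,a_1,a_2,b_0,b_1,b_2,y)
\]
that satisfy the four conditions below. Here $r\in\RR$, $\alpha$ is a partial assignment, and the other entries lie in the lattice $R^{-1}\Z^m$. We write $g_i=a_i-a_0$ and $h_i=b_i-b_0$ for $i=1,2$.
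\begin{itemize}
\item[(i)] $\alpha$ assigns exactly the variables of the clauses on the walk $r$, and it satisfies these clauses.
\item[(ii)] The squared norms of $a_0$, $g_1$, $(\Id-CC^\top)^{-1/2}(g_2-Cg_1)$, $b_0$, $h_1$ and $h_2$ are within $\eps m$ of $m$. Moreover, $|\la b_0,h_i\ra|\le\eps m$ for $i=1,2$, and $\|y\|^2\le2m$.
\item[(iii)] $\la h_2,Sh_1\ra\ge\lambda\|S\|^2-\eps m$ for $S=D$ and for $S=B_\alpha-D$.
\item[(iv)] $\|h_2-\lambda(B_\alpha h_1+y)\|^2\le m-\|C\|^2+\eps m$.
\end{itemize}
The questions and labels are
\[
\begin{array}{ll}
q_1=(r,b_0,b_1),\qquad&\ell_1=(a_0,a_1,\alpha,y),\\
q_2=(r,a_0,a_2),&\ell_2=(b_0,b_2,\alpha),\\
q_3=(r,a_1,a_2),&\ell_3=(b_1,b_2),\\
q_4=(b_0,b_1),&\ell_4=y.
\end{array}
\]
\end{definition}

In the intended solution, $b_i$ is obtained from $a_i$ by the permutation that matches the list with the groups of variables. The vector $y$ is a fingerprint of the whole assignment. It matters that the fourth question does not contain $r$.

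All vectors in a tuple have norm $O(\sqrt m)$, and there are $(O(R))^m$ such lattice vectors. Also $|\RR|=e^{O(m)}$, and each walk admits at most $8^{m+1}$ choices of $\alpha$. Hence the table has size at most $e^{c_3m}$ and can be built in time $e^{c_3m}$, where \emph{$c_3$ depends only on $\eps$}. We compare its value with
\[
\Theta=|\RR|\,R^{3m}\,e^{\Ent(\mu)}.
\]
This number depends on the list, and it is easily computed within a factor of two.

\subsection{The satisfiable case}

\begin{proposition}\label{prop:yes}
If $\eps$ is below an absolute constant and $\varphi$ is satisfiable, then the table of some list has a consistent subset of size at least $\Theta e^{-2\eps m}$.
\end{proposition}

\begin{proof}
Let $\xi=(\xi_1,\dots,\xi_p)$ satisfy $\varphi$. For $r\in\RR$, let $\alpha(r)$ be the restriction of $\xi$ to the variables of the clauses on $r$. Sorting the pairs $(\xi_v,\alpha(r)_v)$ gives a list. Some list $(w,\tau)$ arises from a set $\RR'$ of at least $|\RR|(p+1)^{-6^L}$ walks. For $r\in\RR'$ choose a permutation matrix $Q_r$ such that $(Q_r)_{vs}=1$ implies $(w_s,\tau_s)=(\xi_v,\alpha(r)_v)$. Then $M_r=\Id_J\otimes Q_r\otimes\Id_T$ satisfies
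\begin{equation}\label{eq:honest}
M_rAM_r^\top=B_{\alpha(r)}+[\Pi(\xi)].
\end{equation}
Let $\Omega'$ consist of the tuples in $\Omega$ with $r\in\RR'$, $\alpha=\alpha(r)$, $b_i=M_ra_i$ for $i=0,1,2$, and $y=[\Pi(\xi)]h_1$. This set is consistent.

To count it, fix $r\in\RR'$, let $(a_0,a_1,a_2)\sim\mu$, and define $b_i$ and $y$ by the same formulas. Then $\|y\|\le\|h_1\|$. Every other quantity in (ii)--(iv) is a quadratic form in $(a_0,a_1,a_2)$ with operator norm $O(1)$, and its mean satisfies the corresponding condition with $\eps=0$. For (iii) this follows from \eqref{eq:honest}, since $D$, $B_\alpha-D$ and $[\Pi(\xi)]$ occupy disjoint blocks. For (iv), note that $h_2-\lambda(B_\alpha h_1+y)=M_r(g_2-Cg_1)$.

These quadratic forms, and the logarithm of the density of $\mu$, have variance $O(m)$. So with probability at least $1/2$ they are all within $\eps m/2$ of their means. This event has Lebesgue measure at least $\frac12e^{\Ent(\mu)-\eps m/2}$. Rounding one of its points to the lattice changes each quadratic form by $O(m/R)\le\eps m/2$. As $M_r$ and $[\Pi(\xi)]$ are integer matrices, the rounded point gives a tuple of $\Omega'$. Therefore
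\[
|\Omega'|\ge\tfrac12|\RR'|\,R^{3m}e^{\Ent(\mu)-\eps m/2}\ge\Theta e^{-2\eps m}.\qedhere
\]
\end{proof}

\section{Bounding the value for formulas that are far from satisfiable}\label{sec:sound}

In this section we fix a list and assume that its table satisfies
\begin{equation}\label{eq:large}
\val(\Omega)\ge\Theta e^{-4\eps m}.
\end{equation}
Our objective is to extract an assignment that satisfies almost all clauses. No constant in this section depends on $\kappa$ or $T$.

Let $\omega$ be the random tuple of Lemma \ref{lem:entropy}. Set
\[
\beta_0=(b_0,\alpha),\qquad\beta_1=b_1,\qquad\beta_2=b_2,\qquad X_i=(a_i,\beta_i),\qquad\zeta=(r,X_0).
\]
Multiple subscripts denote tuples, so $a_{01}=(a_0,a_1)$.

To work with densities, we add to each of the six vectors $a_i,b_i$ an independent uniform point of $[0,1/R)^m$, and we keep the notation. This does not change the conditional mutual information between disjoint sets of entries of $\omega$. It turns the conditional entropy of $k$ of these vectors into a differential entropy that is smaller by $km\log R$. Conditions (ii)--(iv) remain true with $O(\eps m)$ in place of $\eps m$.

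\subsection{Properties of a nearly optimal distribution}

\begin{lemma}\label{lem:tight}
The following statements hold.
\begin{itemize}
\item[(a)] $H(r)\approx\log|\RR|$.
\item[(b)] Given $r$, the triple $a_{012}$ is nearly $\mu$ and the pair $(b_0,h_1)$ is nearly standard.
\item[(c)] $I(\beta_i;X_{jk}\,|\,r,a_i)\approx0$ whenever $\{i,j,k\}=\{0,1,2\}$.
\item[(d)] $I(y;r,X_{012}\,|\,b_{01})\approx0$.
\end{itemize}
\end{lemma}

\begin{proof}
We start with the discrete variables. By the chain rule,
\[
H(\ell_1|q_1)=H(a_{01}|r)+H(\beta_{01}|r,a_{01})-H(b_{01}|r)+H(y|r,X_{01}).
\]
So Lemma \ref{lem:entropy} reads
\begin{equation}\label{eq:decomp}
\log\val(\Omega)\le H(r)+\tfrac12H(a_{01}|r)+H(a_2|r,a_{01})+\tfrac12H(b_{01}|r)-S_1-S_2,
\end{equation}
where
\begin{align*}
S_1&=\tfrac12\textstyle\sum_{i<j}H(\beta_{ij}|r,a_{ij})-H(\beta_{012}|r,a_{012}),\\
S_2&=\tfrac12H(y|r,X_{01})+\tfrac12H(y|b_{01})-H(y|r,X_{012}).
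\end{align*}
Clearly $2S_2\ge I(y;r,X_{012}|b_{01})$. For any ordering $(i,j,k)$ of $\{0,1,2\}$, expanding into entropies gives
\begin{equation}\label{eq:S1}
\begin{split}
2S_1={}&I(\beta_{01};a_2|r,a_{01})+I(\beta_{02};a_1|r,a_{02})+I(\beta_{12};a_0|r,a_{12})\\
&+I(\beta_i;\beta_{jk}|r,a_{012})+I(\beta_j;\beta_k|r,a_{012},\beta_i).
\end{split}
\end{equation}

Now pass to the smoothed variables. Let $\mu_{01}$ and $\mu_{2|01}$ be the marginal and conditional laws of $\mu$. By (ii), the negative logarithm of the density of $\mu_{01}$, evaluated at $a_{01}$ or at $b_{01}$, equals $\Ent(\mu_{01})+O(\eps m)$. Likewise, that of $\mu_{2|01}$ equals $\Ent(\mu)-\Ent(\mu_{01})+O(\eps m)$. Hence \eqref{eq:large} and \eqref{eq:decomp} imply
\begin{multline*}
\big(\log|\RR|-H(r)\big)+\tfrac12\KL(a_{01}|r\,\|\,\mu_{01})+\KL(a_2|r,a_{01}\,\|\,\mu_{2|01})\\
+\tfrac12\KL(b_{01}|r\,\|\,\mu_{01})+S_1+S_2=O(\eps m).
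\end{multline*}
All six terms are nonnegative. This proves (a), (b) and (d).

For (c), combine (b) with \eqref{eq:addcond} and \eqref{eq:S1} to get $\KL(a_k|r,X_i,a_j\,\|\,\mu_{k|ij})\approx0$. The same holds with $j$ and $k$ exchanged. Apply Lemma \ref{lem:tensor} conditionally on $(r,X_i)$, with $\nu=\mu_{jk|i}$. The covariance of $\nu$ is well conditioned, being a Schur complement of that of $\mu$. The relative entropies are finite, because our densities are bounded and compactly supported. We obtain $\KL(a_{jk}|r,X_i\,\|\,\mu_{jk|i})\approx0$. By \eqref{eq:addcond} this gives $I(\beta_i;a_{jk}|r,a_i)\approx0$. Finally, $I(\beta_i;\beta_{jk}|r,a_{012})\approx0$ by \eqref{eq:S1}, and adding the two proves (c).
\end{proof}

\begin{lemma}\label{lem:cond}
The following statements hold.
\begin{itemize}
\item[(a)] $(g_1,g_2)$ is nearly $\Nor(0,\Sigma)$ given $\zeta$.
\item[(b)] $h_1$ is nearly standard given $\zeta$.
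\item[(c)] $g_2-Cg_1$ is nearly $\Nor(0,\Id-CC^\top)$ given $(\zeta,X_1,y)$.
\end{itemize}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:tight}(b), the three statements hold if we condition only on $(r,a_0)$, $(r,b_0)$ and $(r,a_{01})$, respectively. By \eqref{eq:addcond}, it remains to bound the information in the additional conditioning. For (a) this is $I(\beta_0;a_{12}|r,a_0)\approx0$. For (c) it is
\[
I(\beta_0;a_2|r,a_{01})+I(\beta_1;a_2|r,X_0,a_1)+I(y;a_2|r,X_{01})\approx0,
\]
by Lemma \ref{lem:tight}(c) and (d). For (b), two applications of Lemma \ref{lem:tight}(c), followed by Lemma \ref{lem:gauss}(c), give
\[
I(X_0;b_1|r)\le I(X_0;X_1|r)\approx I(a_0;a_1|r)\approx\tfrac m2\log2\approx I(b_0;b_1|r).
\]
Hence $I(X_0;b_1|r,b_0)\approx0$.
\end{proof}

\subsection{Recovering an orthogonal matrix}
We now come to the main step. We resample $X_1$ and $X_2$ so that the noise vectors $g_1$ and $g_2$ have correlation $1/2$. Together they then carry a known amount of information about $X_0$. If $h_1$ and $h_2$ were less correlated, then $b_1+b_2$ would estimate $b_0$ better than this information allows. Among centered functions of a Gaussian vector, only linear ones preserve so much correlation.

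\begin{lemma}\label{lem:linear}
There is an orthogonal matrix $M$, depending only on $\zeta$, such that $h_1\simeq Mg_1$ and $h_2\simeq Mg_2$.
\end{lemma}

\begin{proof}
\emph{Step 1: resampling.} For $i=1,2$, Lemmas \ref{lem:cond}(a) and \ref{lem:gauss}(a) provide a standard Gaussian vector $G_i\simeq g_i$ which is independent of $\zeta$ and is generated from $(\zeta,g_i)$. Let $Y_i=(G_i+G_i')/\sqrt2$, where $G_i'$ is a fresh standard Gaussian vector. Then $Y_i$ is standard Gaussian and independent of $\zeta$. By convexity of relative entropy,
\[
\KL\big(Y_i|\zeta,g_i\,\|\,\Nor(g_i/\sqrt2,\Id/2)\big)\le\tfrac12\E\|G_i-g_i\|^2\approx0 .
\]
So, given $\zeta$, the pair $(g_i,Y_i)$ is nearly a pair of standard Gaussian vectors with cross-covariance $\Id/\sqrt2$. By the chain rule, $g_i-Y_i/\sqrt2$ is nearly $\Nor(0,\Id/2)$ given $(\zeta,Y_i)$.

Define a new joint law, marked by a star, as follows. Sample $\zeta$ and an independent standard Gaussian vector $Y$. Then sample $X_1$ and $X_2$ independently, each $X_i$ from its conditional law given $\zeta$ and $Y_i=Y$. This law has three properties:
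\begin{itemize}
\item[(1)] Each pair $(\zeta,X_i)$ keeps its original law.
\item[(2)] Given $\zeta$, the pair $(g_1,g_2)$ is nearly a pair of standard Gaussian vectors with cross-covariance $\Id/2$.
\item[(3)] Given $(\zeta,a_{12})$, the vectors $b_1$ and $b_2$ are independent, and $b_i$ has its original conditional law given $(\zeta,a_i)$.
\end{itemize}
Property (3) holds because $Y_i$ was generated from $(\zeta,a_i)$ and fresh randomness only.

\emph{Step 2: comparing information.} Recall that $a_0$ is nearly standard given $r$. By (2), under the new law and given $r$, the pair $a_{12}$ is nearly Gaussian with covariance $\left(\begin{smallmatrix}2&3/2\\3/2&2\end{smallmatrix}\right)\otimes\Id$. Lemma \ref{lem:gauss}(c) gives
\[
I^*(X_0;a_{12}|r)=\Ent^*(a_{12}|r)-\Ent^*(g_1,g_2|\zeta)\approx\frac m2\log\frac{7/4}{3/4}=\frac m2\log\frac73 .
\]
Next compare the law in (3) with the product of the original laws of $b_i$ given $(r,a_i)$. By \eqref{eq:addcond} and Lemma \ref{lem:tight}(c),
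\[
I^*(X_0;b_{12}|r,a_{12})\le I(b_1;X_0|r,a_1)+I(b_2;X_0|r,a_2)\approx0.
\]
So $I^*(b_0;X_{12}|r)\lesssim\frac m2\log\frac73$. Since $b_0$ is nearly standard given $r$, it follows that
\[
\Ent^*(b_0|r,X_{12})\gtrsim\tfrac m2\log\big(2\pi e\cdot\tfrac37\big).
\]
Gaussian laws maximize entropy for a given second moment. Hence every estimator of $b_0$ from $(r,X_{12})$ has mean square error $\gtrsim\frac37m$. We use the estimator $\frac27(b_1+b_2)$. By (1) and condition (ii),
\[
\tfrac37m\lesssim\E^*\big\|\tfrac37b_0-\tfrac27(h_1+h_2)\big\|^2\approx\tfrac{17}{49}m+\tfrac8{49}\E^*\la h_1,h_2\ra .
\]
Therefore
\begin{equation}\label{eq:corr}
\E^*\la h_1,h_2\ra\gtrsim m/2 .
\end{equation}

\emph{Step 3: Hermite expansion.} For fixed $\zeta$, write $\E[h_i|\zeta,G_i]=\sum_{k\ge0}\phi_{i,k}(G_i)$, where $\phi_{i,k}$ is the Hermite component of degree $k$. In particular $\phi_{i,1}(G_i)=M_iG_i$ for a matrix $M_i$ depending on $\zeta$. By Mehler's formula, $\E[h_i|\zeta,Y_i]=\sum_k2^{-k/2}\phi_{i,k}(Y_i)$. Thus
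\[
\E^*\la h_1,h_2\ra=\sum_{k\ge0}2^{-k}\,\E\la\phi_{1,k}(Y),\phi_{2,k}(Y)\ra .
\]
By Lemmas \ref{lem:cond}(b) and \ref{lem:gauss}(a), there is a standard Gaussian vector $G\simeq h_1$ independent of $\zeta$. So $\phi_{1,0}=\E[h_1|\zeta]\simeq0$, and the term $k=0$ is $\approx0$. Moreover $\sum_k\E\|\phi_{i,k}(Y)\|^2\le\E\|h_i\|^2\approx m$. Put $t=\E\|M_1\|^2+\E\|M_2\|^2$, so that $t\lesssim2m$. The terms with $k\ge2$ contribute $\lesssim(2m-t)/8$. Hence \eqref{eq:corr} gives
\[
\frac m2\lesssim\frac12\E\la M_1,M_2\ra+\frac{2m-t}8=\frac m4+\frac t8-\frac14\E\|M_1-M_2\|^2 .
\]
It follows that $t\approx2m$ and $M_1\simeq M_2$. As $\E\|h_i-M_iG_i\|^2=\E\|h_i\|^2-\E\|M_i\|^2$, we also get $h_i\simeq M_iG_i$.

\emph{Step 4: orthogonality.} Let $M$ be a polar factor of $M_1$, and let $\sigma_1,\dots,\sigma_m$ be the singular values of $M_1$. Given $\zeta$, the cross-covariance of $G_1$ and $G$ has operator norm at most one. So
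\[
\E\big[\|M_1G_1-G\|^2\,\big|\,\zeta\big]\ge\sum_k(\sigma_k^2-2\sigma_k+1)=\|M_1-M\|^2 .
\]
Since $M_1G_1\simeq h_1\simeq G$, we obtain $M_1\simeq M$. Thus $h_i\simeq M_iG_i\simeq MG_i\simeq Mg_i$ for $i=1,2$.
\end{proof}

\subsection{Recovering an assignment}
We return to the original law. The next lemma shows that $M$ has nearly the same shape as the matrix $M_r$ in \eqref{eq:honest}.

\begin{lemma}\label{lem:shape}
There is an orthogonal matrix $Q$ of order $p$, depending only on $\zeta$, such that
\begin{equation}\label{eq:match}
T\cdot\E\sum_{(v,s):\ \alpha_v\ne\tau_s}Q_{vs}^2\approx0
\end{equation}
and $y\simeq[W]h_1$, where $W=(Q\otimes\Id_T)\,\Pi(w)\,(Q\otimes\Id_T)^\top$.
\end{lemma}

\begin{proof}
Let $S$ be a function of $\zeta$ with $\|S\|_{\op}=O(1)$. Lemmas \ref{lem:linear}, \ref{lem:cond}(a) and \ref{lem:gauss}(b) give $\E\la h_2,Sh_1\ra\approx\lambda\,\E\la S,MAM^\top\ra$. Since $\alpha$ is part of $\zeta$, condition (iii) implies
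\begin{equation}\label{eq:stat}
\E\la S,MAM^\top\ra\gtrsim\E\|S\|^2\qquad\text{for }S=D\text{ and }S=B_\alpha-D .
\end{equation}
Take first $S=D$. As $A-D$ is skew-symmetric,
\[
\sum_{i,j}(i-j)^2\|M_{ij}\|^2=\|MD-DM\|^2=2\|D\|^2-2\la D,MAM^\top\ra .
\]
So the blocks of $M$ satisfy $M_{ij}\simeq0$ for $i\ne j$.

Now take $S=B_\alpha-D$. Let $\mathcal E$ consist of the positions $(1,j)$ with $j\ge2$ and $(2,j)$ with $j\ge4$. At these positions the blocks $A_{ij}$ and $S_{ij}$ are orthogonal, and $\|S\|^2=2|\mathcal E|pT$. Replacing $M$ by its block-diagonal part in \eqref{eq:stat} gives
\[
\sum_{(i,j)\in\mathcal E}\E\la S_{ij}M_{jj},M_{ii}A_{ij}\ra\gtrsim|\mathcal E|\,pT .
\]
Both matrices in each inner product have squared norm at most $pT$. Therefore
\begin{equation}\label{eq:inter}
M_{ii}A_{ij}\simeq S_{ij}M_{jj}\qquad\text{for all }(i,j)\in\mathcal E .
\end{equation}

The positions $(1,j)$ show that $M_{jj}\simeq M_{11}$ for all $j$. The positions $(2,j)$ with $j\ge5$ then allow us to apply Lemma \ref{lem:kassabov} to $M_{11}$. As $p\le\eps m$, we obtain $M\simeq\Id_J\otimes Q\otimes\Id_T$ for some matrix $Q$ depending on $\zeta$. Since $M$ is orthogonal, replacing $Q$ by its polar factor at most doubles the distance. So we may take $Q$ orthogonal.

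The position $(2,4)$ in \eqref{eq:inter} gives $(Q\otimes\Id_T)\Pi(\tau)\simeq\Pi(\alpha)(Q\otimes\Id_T)$. The difference has the blocks $Q_{vs}(\pi(\tau_s)-\pi(\alpha_v))$, so \eqref{eq:match} follows from Lemma \ref{lem:code}. Altogether we have
\begin{equation}\label{eq:conj}
MAM^\top\simeq B_\alpha+[W].
\end{equation}

It remains to identify $y$. By Lemma \ref{lem:cond}(c), $g_2\simeq Cg_1+G''$, where $G''\sim\Nor(0,\Id-CC^\top)$ is independent of $(\zeta,X_1,y)$. Hence $h_2\simeq MCM^\top h_1+MG''$, and
\[
\E\|h_2-\lambda(B_\alpha h_1+y)\|^2\approx\lambda^2\,\E\|(MAM^\top-B_\alpha)h_1-y\|^2+m-\|C\|^2 .
\]
Condition (iv) now gives $y\simeq(MAM^\top-B_\alpha)h_1$. By \eqref{eq:conj} and Lemmas \ref{lem:cond}(b) and \ref{lem:gauss}(b), this implies $y\simeq[W]h_1$.
\end{proof}

The matrix $W$ encodes an assignment, but this assignment could still depend on the walk. The fourth question rules this out. Let $V=(b_0,b_1,y)$. Using fresh randomness, draw $\zeta'$ from the conditional law of $\zeta$ given $V$. Let $Q'$ and $W'$ be the matrices that Lemma \ref{lem:shape} attaches to $\zeta'$.

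\begin{lemma}\label{lem:bind}
We have $W\simeq W'$ and $I(r;\zeta')\approx0$.
\end{lemma}

\begin{proof}
Lemma \ref{lem:cond}(b) and \eqref{eq:addcond} give $I(\zeta;b_1|b_0)\approx0$. With Lemma \ref{lem:tight}(d) we get $I(\zeta;V|b_0)\approx0$. Since $b_0$ is part of $\zeta$,
\[
I(h_1;\zeta'|\zeta)\le I(V,\zeta;\zeta'|b_0)=I(V;\zeta'|b_0)\approx0 .
\]
So $h_1$ is nearly standard given $(\zeta,\zeta')$. The pairs $(\zeta,V)$ and $(\zeta',V)$ have the same law, and thus $[W]h_1\simeq y\simeq[W']h_1$. By Lemma \ref{lem:gauss}(b),
\[
2\,\E\|W-W'\|^2=\E\|[W]-[W']\|^2\approx\E\|([W]-[W'])h_1\|^2\approx0 .
\]
Finally, $I(r;\zeta')\le I(r;V)=I(r;b_{01})+I(r;y|b_{01})\approx0$ by Lemma \ref{lem:tight}(b) and (d).
\end{proof}

\begin{proposition}\label{prop:no}
There is $\eps_0>0$, depending only on $\gamma$ and $\Delta$, with the following property. If $\eps\le\eps_0$ and $\varphi$ is $\gamma$-far from satisfiable, then $\val(\Omega)<\Theta e^{-4\eps m}$ for every list.
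\end{proposition}

\begin{proof}
Suppose that \eqref{eq:large} holds. For $u\in\{0,1\}^L$, let $P_u$ be the orthogonal projection onto the span of the columns $Qe_s$ with $w_s=u$. Then $\sum_uP_u=\Id_p$ and $W=\sum_uP_u\otimes\pi(u)$. Define $P'_u$ from $Q'$ in the same way. The numbers $\la P_u,P'_{u'}\ra$ are nonnegative and add up to $p$. By Lemma \ref{lem:code},
\begin{equation}\label{eq:proj}
\|W-W'\|^2=\sum_{u,u'}\la P_u,P'_{u'}\ra\,\|\pi(u)-\pi(u')\|^2\ge T\sum_{u\ne u'}\la P_u,P'_{u'}\ra=\frac T2\sum_u\|P_u-P'_u\|^2 .
\end{equation}

Draw an assignment $\xi$ from $\zeta'$ and fresh randomness, setting $\xi_v=u$ with probability $\|P'_ue_v\|^2$. Let $\mathcal B\subseteq[p]$ be the set of groups $v$ for which $\xi_v$ does not extend $\alpha_v$. Since $w_s$ extends $\tau_s$, the sum of $\|P_ue_v\|^2$ over the words $u$ that do not extend $\alpha_v$ is at most $\sum_{s:\,\tau_s\ne\alpha_v}Q_{vs}^2$. Using $\|P'_ue_v\|^2\le2\|P_ue_v\|^2+2\|(P_u-P'_u)e_v\|^2$, we find
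\[
\E|\mathcal B|\le2\,\E\sum_{(v,s):\ \alpha_v\ne\tau_s}Q_{vs}^2+2\,\E\sum_u\|P_u-P'_u\|^2 .
\]
By \eqref{eq:match}, \eqref{eq:proj} and Lemma \ref{lem:bind}, it follows that $\frac mp\,\E|\mathcal B|=JT\,\E|\mathcal B|\approx0$.

Let $\mathcal F$ be the set of clauses that are violated by $\xi$ and have no variable in a group from $\mathcal B$. Let $\theta$ be its density. There are at least $N/3\ge pL/6$ clauses, and at most $\Delta L|\mathcal B|$ of them meet a group from $\mathcal B$. So $\theta\ge\gamma-6\Delta|\mathcal B|/p$. By condition (i), the walk $r$ avoids $\mathcal F$. As $\mathcal F$ is determined by $(\xi,\mathcal B)$, Lemma \ref{lem:walk} gives
\[
H(r|\xi,\mathcal B)\le\log|\RR|-\tfrac m2\,\E\theta .
\]
On the other hand, Lemmas \ref{lem:tight}(a) and \ref{lem:bind} and the bound $p\le\eps m$ give
\[
H(r|\xi,\mathcal B)\ge H(r)-I(r;\zeta')-p\log2\approx\log|\RR| .
\]
Thus $m\,\E\theta\approx0$. We conclude that $\gamma\le c_1\Delta\,\eps^{c_2}$ for absolute constants $c_1,c_2>0$, which is false for small $\eps$.
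\end{proof}

\section{Hardness of approximation over $\K=[0,1]^n$}\label{sec:main}

We can now prove the main result. To \emph{estimate} a number $z\ge0$ within a factor $\Gamma$ means to return a number in $[z/\Gamma,\Gamma z]$.

\begin{theorem}\label{th:main}
Under Gap-ETH there is a constant $c>0$ with the following property. Fix $d$, and consider polynomials $f$ in $n$ variables with integer coefficients and degree at most $d$.
\begin{itemize}
\item[(a)] If $d\ge4$, no polynomial-time algorithm estimates $\favg-\fmin$ within a factor $n^{cd}$, even for square-free $f$. In particular, none computes an upper bound with ratio $n^{-cd}$.
\item[(b)] If $d\ge4$, no polynomial-time algorithm estimates $\favg-f^H_n$ or $\favg-f^{beta}_n$ within a factor $n^{cd}$.
\item[(c)] If $d\ge8$, no polynomial-time algorithm computes a number $\hat f$ with
\[
0\le\hat f-\fmin\le(1-n^{-cd})(\fmax-\fmin).
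\]
\end{itemize}
\end{theorem}

\begin{proof}
Fix $\eps$ small enough for Propositions \ref{prop:yes} and \ref{prop:no}. It depends only on $\gamma$ and $\Delta$, and so does the constant $c_3$ of Section \ref{sec:table}. Set $c=\eps/(64c_3)$. Suppose that one of the algorithms exists for some $d$. We use it to solve the problem in Assumption \ref{ass:gap}, choosing $\kappa$ at the end.

Given $\varphi$, go through all lists with a nonempty table. For each one, compute $F$ and $s$ as in Lemma \ref{lem:cube}. If $\varphi$ is satisfiable, then some list has
\[
F_{\max}\ge\tfrac19s^4\Theta e^{-2\eps m}.
\]
If $\varphi$ is $\gamma$-far from satisfiable, then every list has $F_{\max}<s^4\Theta e^{-4\eps m}$.

For (a) and (b), let $t=\lfloor d/4\rfloor$ and let $f$ be the product of $t$ copies of $F$ in disjoint variables. Then $\favg=0$ and $\fmin=-F_{\max}^t$. For (b), note that $f$ is a square-free form of degree $4t$ in the variables $2x_i-1$, so it has a minimizer at a vertex of $\K$. Under the density $2x_i$ or $2(1-x_i)$, the variable $2x_i-1$ has mean $\pm\frac13$. Choosing the signs according to the minimizer gives
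\[
\fmin\le f^{beta}_n\le f^H_n\le3^{-4t}\fmin .
\]
For (c), let $t=2\lfloor d/8\rfloor$ and $f=-F^t$. Then $\fmax=0$ and $\fmin=-F_{\max}^t$, so $-\hat f$ lies between $n^{-cd}F_{\max}^t$ and $F_{\max}^t$.

In each case $t\ge d/8$, and $f$ has $n\le e^{4c_3m}$ variables when $N$ is large. Hence $n^{cd}\le e^{\eps mt/2}$. The algorithm therefore estimates $F_{\max}$ within a factor $81e^{\eps m/2}$. The two bounds on $F_{\max}$ above differ by the factor $e^{2\eps m}/9$, so for large $N$ this distinguishes the two cases.

The number of lists is polynomial in $N$. So the total running time is at most $e^{c_4m}$ for large $N$, where $c_4$ depends on $\eps$, $d$ and the algorithm, but not on $\kappa$. Since $m\le2JN/\kappa$, the time is $O(2^{\delta N})$ once $\kappa$ is large enough. This contradicts Gap-ETH.
\end{proof}

Together with Proposition \ref{prop:pos}, this shows that under Gap-ETH the best ratio in \eqref{eq:ratio} attainable in polynomial time is $n^{-\Theta(d)}$ for $d\ge4$.

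An instance of Max-4-CSP consists of variables over a finite alphabet and of constraints on four variables each, given by their lists of satisfying tuples. The goal is to satisfy as many constraints as possible.

\begin{corollary}\label{cor:csp}
Under Gap-ETH there is a constant $c'>0$ such that no polynomial-time algorithm estimates the optimum of Max-4-CSP instances of size $n$ within a factor $n^{c'}$.
\end{corollary}

\begin{proof}
Given a table, introduce a variable for each $j\in[4]$ and each value $q$ of $q_j$, with the labels as alphabet. For each $\omega\in\Omega$, add the constraint that the variable $(j,q_j(\omega))$ takes the value $\ell_j(\omega)$ for all $j\in[4]$. The optimum is the largest size of a consistent subset, and it is at most $\val(\Omega)$. Propositions \ref{prop:yes} and \ref{prop:no} thus give a gap $e^{2\eps m}$ on instances of size $e^{O(c_3m)}$. We conclude as in the proof of Theorem \ref{th:main}.
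\end{proof}

\section{Concluding remarks}\label{sec:concl}

We close with the limits of these results.
\begin{itemize}
\item
The constant $c$ depends on the parameters $\gamma$ and $\Delta$ of Gap-ETH, and our proof gives a very small value. Theorem \ref{th:main} shows that the optimal exponent grows linearly with $d$. It does not decide whether the exponent $d/2-1$ of \cite{HLZ} can be improved.
\item
Cubic polynomials are not covered. Three factors of our form force the map $g_i\mapsto h_i$ to be orthogonal, and all three must know the walk. The fourth factor makes the encoded assignment nearly independent of the walk. We do not know how to dispense with it.
\item
The reduction takes time $2^{\delta N}$ for an arbitrarily small $\delta>0$, so it does not prove NP-hardness. In particular, Corollary \ref{cor:csp} gives the hardness factor predicted by the sliding scale conjecture, but not the conjecture itself. The reduction is deterministic. If Gap-ETH is assumed for randomized algorithms, the conclusions extend to randomized algorithms.
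\item
The hypercube enters through Lemma \ref{lem:cube}, which provides a separate unit ball for every question. A single Euclidean ball or sphere would allow a solution to concentrate on a few questions, and our argument does not apply there.
\end{itemize}

\end{document}
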